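\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\sing}{sing}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\Pu{\mathbb P^1}
\def\fa{\mathfrak a}

\begin{document}

\title[Suspensions of rational maps]
{Suspensions of rational maps and codimension one foliations on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every rational self-map of the Riemann sphere of degree at least two is the transverse dynamics of a holomorphic foliation on a compact complex threefold.
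As a consequence, the conjecture that a codimension one foliation on a compact complex manifold is transversely projective or comes from a surface is false in every dimension at least three.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\sloppy

\section{Introduction}

This paper is about the transverse structure of singular holomorphic foliations of codimension one on compact complex manifolds.

Cousin and Pereira \cite{CP} proved that a transversely affine foliation on a projective manifold with zero first Betti number is the pull-back of a Riccati foliation on a surface, or is given by a closed rational $1$-form on a generically finite covering. Loray, Pereira and Touzet \cite{LPT} removed the topological hypothesis and classified the transversely projective foliations on projective manifolds. These results owe much of their interest to the following conjecture, which goes back to Brunella and Lins Neto; see \cite{CLLPT2} and \cite[Conjecture 1.2]{Per}.

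\begin{conj}
A codimension one foliation on a compact complex manifold is transversely projective, or is everywhere tangent to a foliation by compact subvarieties of codimension two.
\end{conj}

The second alternative covers the meromorphic pull-backs of foliations on surfaces. Cousin and Pereira observe that Inoue surfaces prevent their theorem from extending to all compact complex manifolds. The foliations in question are transversely affine, so they agree with the conjecture. We prove that the conjecture itself fails, in every dimension in which it is not trivially true.

\begin{THM}\label{THM:A}
For every $n\ge 3$ there exist a compact complex manifold $X$ of dimension $n$ and a codimension one foliation $\F$ on $X$ with the following properties.
\begin{enumerate}
\item There is no proper analytic subset of $X$ outside of which $\F$ has a transverse projective structure.
\item The compact subvarieties of positive dimension tangent to $\F$ are all contained in a set of measure zero. In particular, $\F$ is not the meromorphic pull-back of a foliation on a manifold of smaller dimension.
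\end{enumerate}
Both properties persist on every generically finite covering of $X$.
\end{THM}

Our manifolds have first Betti number one, so they are not bimeromorphic to K\"ahler manifolds. Theorem \ref{THM:A} therefore says nothing about the projective case of the conjecture \cite[Conjecture 1.2]{Bar}, nor about the K\"ahler case.

The examples come from the iteration of rational maps. Let $f$ be an endomorphism of a projective manifold $B$. We call a foliated compact complex manifold $(X,\F)$ a {\bf suspension} of $f$ if, after cutting $X$ along a real hypersurface, $\F$ is defined by a holomorphic map onto $B$ with connected general fiber, and the boundary values $t_-,t_+$ of this map on the two sides of the cut satisfy $t_+=f\circ t_-$. The {\bf grand orbit} of $b\in B$ is the set of points $c$ such that $f^i(c)=f^j(b)$ for some $i,j\ge 0$.

\begin{THM}\label{THM:B}
Let $f:\Pu\to\Pu$ be a rational map of degree at least two and let $n\ge 3$. Then $f$ has a suspension $(X,\F)$ of dimension $n$ such that the following assertions hold.
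\begin{enumerate}
\item Each grand orbit without critical points corresponds to one leaf of $\F$. If the orbit contains no periodic point, this leaf is biholomorphic to the complement of a closed totally disconnected subset of $\C^{n-1}$.
\item $\F$ is transversely projective if and only if $f$ is conjugate to a power map, to a Chebyshev polynomial up to sign, or to a Latt\`es map. In these cases $\F$ is transversely affine.
\item $\pi_1(X)=\Z$. If $n=3$, every meromorphic function on $X$ is constant.
\end{enumerate}
\end{THM}

Thus Julia sets appear as transversals of invariant sets of foliations.

\begin{COR}\label{COR:C}
Suppose that the Julia set $J$ of $f$ contains no critical point. Then the foliation of Theorem \ref{THM:B} has a compact minimal set, disjoint from $\sing\F$, which is locally the product of an open subset of $J$ with a ball. In particular, there are foliations on compact complex threefolds which are not transversely projective and which leave invariant a smooth compact real analytic Levi-flat hypersurface.
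\end{COR}

The main evidence for the conjecture beyond the algebraic category is due to Cerveau, Lins Neto, Loray, Pereira and Touzet \cite{CLLPT1,CLLPT2}. They proved that if some meromorphic vector field is generically transverse to $\F$, then $\F$ is transversely projective or is the pull-back of a foliation on an algebraic manifold. Our examples show that the vector field cannot be dispensed with.

The construction combines two classical ideas. The first is Hirsch's suspension of a non-invertible covering map \cite{Hir,BHS}: one thickens the map to a self-embedding of a solid torus, removes the image, and glues the two boundary components. The second is Kato's construction of compact complex manifolds from an embedding of a ball in a modification of itself \cite{Kato}. For compact quotients attached to polynomial automorphisms see \cite{DO,OR}, and for the analogy between rational maps and transversely holomorphic foliations see \cite{GGS}. The new point is Proposition \ref{P:lift}. It says that a \emph{ramified} endomorphism can be thickened to an open holomorphic embedding, provided that the target is modified along a compact set. Its proof works in any codimension.

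\begin{THM}\label{THM:D}
Let $f$ be an endomorphism of a projective manifold $B$ of dimension $m\ge1$. Suppose that $H$ and $f^*H-H$ are ample for some divisor $H$. Then for every $k\ge m+1$ the map $f$ has a suspension of dimension $m+k$, whose leaf through almost every point is biholomorphic to the complement of a closed totally disconnected subset of $\C^k$.
\end{THM}

\tableofcontents

\section{Transversely projective foliations}

\subsection{Definition}
Manifolds are connected. A foliation $\F$ on a complex manifold $X$ is given by a saturated involutive coherent subsheaf $T\F\subset TX$. A holomorphic map $t:X\to B$ which is generically a submersion defines the foliation with $T\F=\ker dt$. An irreducible subvariety $Z\not\subset\sing\F$ is {\bf tangent} to $\F$ if its tangent space at a general point is contained in $T\F$. A {\bf generically finite covering} is a generically finite surjective holomorphic map between compact manifolds.

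A codimension one foliation is {\bf transversely projective} if, outside a proper closed analytic subset of $X$, it is defined by local submersions to $\Pu$ which differ by M\"obius transformations. We call them the distinguished first integrals. No condition is imposed along the analytic subset. This class therefore contains the singular transversely affine and singular transversely projective foliations of \cite{CP}.

In a local coordinate $z$, a projective structure on a Riemann surface is determined by the Schwarzian derivative $S=\{\varphi,z\}$ of any of its charts $\varphi$. Its pull-back under a local biholomorphism $u$ is determined by
\begin{equation}\label{E:schwarz}
(S\circ u)\,(u')^2+\{u,z\}\,.
\end{equation}
Conversely, any collection of holomorphic functions which transforms by this rule defines a projective structure. The same description applies to transverse projective structures, with $z$ a local submersive first integral.

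\begin{lemma}\label{L:descent}
Let $p:Y\to X$ be a generically finite covering. If $p^*\F$ is transversely projective then so is $\F$.
\end{lemma}
\begin{proof}
Outside a proper analytic subset of $X$, the foliation is smooth, $p$ is an unramified covering, and the transverse structure of $p^*\F$ is defined on every sheet. Given a local submersive first integral $z$ of $\F$, each sheet provides a Schwarzian derivative $S_i(z)$. The rule (\ref{E:schwarz}) is affine in $S$, so the mean of the $S_i$ obeys it too.
\end{proof}

\subsection{Projective structures invariant by a rational map}
Let $f:\Pu\to\Pu$ have degree at least two. We use the following standard facts \cite[\S 4]{Mil}. The set $\mathcal E$ of points with finitely many iterated preimages is completely invariant and consists of at most two points, all of them critical. The Julia set is compact, infinite and completely invariant, and it lies in the closure of the set of iterated preimages of any point outside $\mathcal E$.

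We call $f$ {\bf integrable} if it is conjugate to a power map $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. According to \cite[\S 4]{MilL} (see also \cite[\S 9]{DH}), $f$ is integrable if and only if there is a function $\nu:\Pu-\mathcal E\to\Z_{>0}$, equal to $1$ outside a finite set, such that
\begin{equation}\label{E:nu}
\nu(f(b))=\nu(b)\cdot\deg_b f\,.
\end{equation}
The critical points of an integrable map have finite forward orbits. Moreover, such a map satisfies $f^*q=\lambda q$ for a constant $\lambda$ and a nonzero meromorphic $r$-differential $q$, for some $r\ge 1$.

For structures with meromorphic singularities the next result is contained in \cite{Cas}. We need to allow arbitrary isolated singularities, so we give the proof.

\begin{prop}\label{P:integrable}
If $f$ preserves a projective structure defined on the complement of a finite set $\Delta\subset\Pu$, then $f$ is integrable.
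\end{prop}
\begin{proof}
Let $b\notin\mathcal E$. Choose $j\ge0$ and $c\notin\Delta$ with $f^j(c)=b$. In suitable coordinates $z$ at $c$ and $\zeta$ at $b$, the map $f^j$ is $\zeta=z^e$. Let $S(\zeta)$ describe the structure on a punctured neighborhood of $b$. By invariance and (\ref{E:schwarz}), the function
\[
e^2z^{2e-2}S(z^e)+\frac{1-e^2}{2z^2}
\]
is holomorphic at $0$. Hence $\zeta^2S(\zeta)$ tends to $(1-e^{-2})/2$ as $\zeta\to0$. This limit is independent of the coordinate $\zeta$, so $e$ depends only on $b$. Put $\nu(b)=e$. Taking $j=0$ shows that $\nu=1$ outside $\Delta$. Using the same point $c$ for $b$ and for $f(b)$ gives (\ref{E:nu}).
\end{proof}

\section{Thickening an endomorphism}

\subsection{The thickened map}\label{S:data}
Let $B$ be a projective manifold of dimension $m$, and let $f:B\to B$ be a finite morphism of degree $d\ge 2$ with ramification divisor $R$. We assume that we are given
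\begin{itemize}
\item a line bundle $L$ on $B$ such that $f^*L$ is very ample; and
\item a nonzero section $g$ of $f^*L\otimes L^{-1}$ whose divisor $D$ satisfies $D\ge R$.
\end{itemize}
When $B=\Pu$ we always take $L=T\Pu$ and $g=df$, so that $D=R$. Under the hypothesis of Theorem \ref{THM:D}, the map $f$ is finite because $f^*H$ is ample, and $d\ge2$ because $(f^*H)^m>H^m$. In this case $L=\mathcal O_B(aH)$ works for $a\gg0$, since $a(f^*H-H)-R$ is then linearly equivalent to an effective divisor.

Fix $k\ge m+1$ and let $\tau:E\to B$ be the total space of $L^{\oplus k}$. A section $h$ of $f^*L^{\oplus k}$ defines a map
\[
\iota:B\longrightarrow E,\qquad \iota(b)=h(b)\in E_{f(b)}\,.
\]

\begin{lemma}\label{L:embedding}
For general $h$ the map $\iota$ is an embedding.
\end{lemma}
\begin{proof}
The pairs $b\ne c$ with $f(b)=f(c)$ form a variety of dimension $m$. As $f^*L$ is very ample, the equality $\iota(b)=\iota(c)$ imposes $k>m$ independent linear conditions on $h$. Hence $\iota$ is injective for general $h$.

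Let $Y\subset B$ be an irreducible subvariety along which $\dim\ker df\ge j$. The restriction of $f$ to $Y$ is finite, hence generically immersive, so $\dim Y\le m-j$. Therefore the tangent directions $[v]$ with $df(v)=0$ form a variety of dimension at most $m-1$. For each of them, $d\iota(v)=0$ imposes $k$ independent linear conditions on $h$. Hence $\iota$ is an immersion for general $h$.
\end{proof}

Fix such an $h$ and define $\Phi:E\to E$ by
\[
\Phi(w)=h(b)+g(b)\,w\in E_{f(b)}\qquad\text{for } w\in E_b\,.
\]
Then $\tau\circ\Phi=f\circ\tau$, and the restriction of $\Phi$ to the zero section is $\iota$. For $b\notin D$ the map $\Phi:E_b\to E_{f(b)}$ is an affine isomorphism. For $b\in D$ it contracts $E_b$ to the point $\iota(b)$.

\subsection{Lifting to a modification}

\begin{prop}\label{P:lift}
There exist a complex manifold $\widetilde E$, a proper modification $\pi:\widetilde E\to E$ which is an isomorphism over $E-\iota(D)$, and an open embedding $\sigma$ of a neighborhood of the zero section of $E$ into $\widetilde E$, such that $\pi\circ\sigma=\Phi$.
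\end{prop}
\begin{proof}
Let $b_0\in B$. Trivialize $L$ near $b_0$ and near $f(b_0)$, and denote the corresponding fiber coordinates on $E$ by $w_1,\dots,w_k$ and $W_1,\dots,W_k$. Then $g$ becomes a function near $b_0$, divisible by the Jacobian determinant $\delta$ of $f$. For a germ $a$ of holomorphic function on $E$ at $\iota(b_0)$, Taylor's formula along the fibers gives
\begin{equation}\label{E:taylor}
a\circ\Phi=a\circ\iota+g\sum_{i=1}^k w_i\Big(\frac{\partial a}{\partial W_i}\circ\iota\Big)+g^2\,O(w^2)\,.
\end{equation}
Here $O(w^j)$ stands for an element of the ideal $(w_1,\dots,w_k)^j$.

Let $\fa\subset\mathcal O_E$ be the sheaf of germs $a$ such that
\[
a\circ\iota\in(\delta g)\qquad\text{and}\qquad \frac{\partial a}{\partial W_i}\circ\iota\in(\delta)\quad\text{for } i=1,\dots,k\,.
\]
These conditions do not depend on the trivializations, and they are empty away from $\iota(D)$. The first one defines the coherent ideal of the closed subspace $\iota(R+D)$. On this ideal the maps $a\mapsto(\partial a/\partial W_i)\circ\iota \bmod\delta$ are $\mathcal O_E$-linear, by the Leibniz rule. Thus $\fa$ is a coherent ideal. Since $\delta$ divides $g$, formula (\ref{E:taylor}) shows that $\delta g$ divides $a\circ\Phi$ for every $a\in\fa$.

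We now exhibit $k+1$ elements of $\fa$. As $\iota$ is an embedding, there are germs $\alpha,\beta$ on $E$ with $\alpha\circ\iota=\delta$ and $\beta\circ\iota=g/\delta$. Then $a_0=\alpha^2\beta$ belongs to $\fa$, and (\ref{E:taylor}) gives
\begin{equation}\label{E:a0}
a_0\circ\Phi=\delta g\,\big(1+O(w)\big)\,.
\end{equation}
Next, let $N$ be the normal bundle of $\iota$, and consider the natural morphism of rank $k$ bundles $\theta:\iota^*(\ker d\tau)\to N$. Since $\tau\circ\iota=f$, its cokernel is the cokernel of $df:TB\to f^*TB$, which is annihilated by $\delta$. Hence $\delta\theta^{-1}$ is holomorphic, and so is its transpose. This means that each $\delta\,dW_j$ is the restriction to the fibers of $\tau$ of a holomorphic section of the conormal bundle $N^*$. We thus obtain germs $a_1,\dots,a_k$ vanishing on $\iota(B)$ such that $(\partial a_j/\partial W_i)\circ\iota$ equals $\delta$ for $i=j$ and $0$ for $i\neq j$. They belong to $\fa$, and (\ref{E:taylor}) gives
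\begin{equation}\label{E:aj}
a_j\circ\Phi=\delta g\,\big(w_j+O(w^2)\big)\,.
\end{equation}

Let $E'\to E$ be the normalization of the blow-up of $\fa$. By (\ref{E:a0}), the pull-back of $\fa$ under $\Phi$ is an invertible ideal near the zero section, generated near $(b_0,0)$ by $a_0\circ\Phi$. Hence $\Phi$ lifts there to the blow-up. It lifts further to a map $\sigma$ with values in $E'$, because the source is smooth and $\Phi^{-1}(\iota(D))$ is nowhere dense. The functions $a_j/a_0$ are holomorphic at $x=\sigma(b_0,0)$. By (\ref{E:a0}) and (\ref{E:aj}),
\[
(a_j/a_0)\circ\sigma=w_j+O(w^2)\,.
\]
Choose germs $z_1,\dots,z_m$ on $E$ which restrict to coordinates on $\iota(B)$. The pull-backs under $\sigma$ of the $z_i$ and of the $a_j/a_0$ form a system of coordinates at $(b_0,0)$. Therefore $\sigma^*:\mathcal O_{E',x}\to\mathcal O_{E,(b_0,0)}$ is surjective. Since $E'$ is normal, both rings are integral domains of dimension $m+k$, so $\sigma^*$ is an isomorphism.

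Thus $\sigma$ is a local biholomorphism along the zero section. It is injective on the zero section because $\iota$ is injective. By compactness it is injective on a neighborhood, and is therefore an open embedding into the smooth locus of $E'$. To finish, take for $\widetilde E$ a resolution of $E'$ which is an isomorphism over the smooth locus.
\end{proof}

\begin{example}[A quadratic polynomial]\label{E:quadratic}
Let $f(z)=z^2+1$, $k=2$ and $h=(z,z^3)$. Up to a constant factor in $g$,
\[
\Phi(z,w_1,w_2)=\big(z^2+1,\; z(1+w_1),\; z(z^2+w_2)\big)\,.
\]
Write $(1+T,W_1,W_2)$ for the coordinates on the target. Blow up the point $T=W_1=W_2=0$, and then the line along which the exceptional plane meets the strict transform of $\{T=0\}$. In the chart $(W_1,\,T/W_1^2,\,W_2/W_1)$ the lift of $\Phi$ is
\[
\Big(z(1+w_1),\ \frac1{(1+w_1)^2},\ \frac{z^2+w_2}{1+w_1}\Big)\,,
\]
which is invertible at the origin. The critical point at infinity is treated in the same way. So four blow-ups suffice in this case.
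\end{example}

\section{Proof of Theorem \ref{THM:D}}\label{S:suspension}

We keep the notation of the previous section.

\subsection{The manifold}
Choose a Hermitian metric on $L$, scaled so that $|\iota(b)|<1/4$ for every $b\in B$. Put $U(r)=\{w\in E;\ |w|<r\}$ and $U=U(1)$, and let $U_b=U\cap E_b$ be the unit ball of $E_b$.

Replacing $g$ by $\varepsilon g$ amounts to composing $\Phi$ and $\sigma$ on the right with $w\mapsto\varepsilon w$, and does not affect $\pi$. Taking $\varepsilon$ small, we may assume that
\begin{equation}\label{E:small}
\sigma \text{ is an open embedding on } U(2)\qquad\text{and}\qquad \Phi(U(2))\subset U(1/2)\,.
\end{equation}
In particular $|g|\le1/4$. We identify $\widetilde E$ with $E$ over $E-\iota(D)$, and set
\[
P=\pi^{-1}(\overline U)-\sigma(U)\,.
\]
This is a compact manifold whose boundary is the disjoint union of the connected hypersurfaces $\partial U$ and $\sigma(\partial U)$. It is connected, being the complement in $\pi^{-1}(\overline U)$ of a tubular neighborhood of a submanifold of real codimension $2k\ge4$.

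Let $X$ be the compact manifold obtained from $P$ by identifying each $w\in\partial U$ with $\sigma(w)$. The shell $\Sigma=\{w\in E;\ 3/4<|w|<5/4\}$ embeds in $X$, as a neighborhood of the seam, through
\[
w\longmapsto
\begin{cases}
w&\text{if } |w|\le1,\\
\sigma(w)&\text{if } |w|\ge1.
\end{cases}
\]
The shell $\Sigma$ and the interior $P^\circ$ of $P$ cover $X$. The transition between them is the identity on $\Sigma_-=\Sigma\cap\{|w|<1\}$ and is $\sigma$ on $\Sigma_+=\Sigma\cap\{|w|>1\}$. Hence $X$ is a compact complex manifold of dimension $m+k$.

\subsection{The foliation and its leaves}
Let $t=\tau\circ\pi:P\to B$. We have
\begin{equation}\label{E:glue}
t=\tau\quad\text{on }\Sigma_-\qquad\text{and}\qquad t\circ\sigma=f\circ\tau\quad\text{on }\Sigma_+\,.
\end{equation}
The maps $\tau$ and $f\circ\tau$ define the same foliation. Therefore the foliation defined by $t$ on $P^\circ$ and the one defined by $\tau$ on $\Sigma$ glue to a foliation $\F$ of codimension $m$ on $X$.

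For a grand orbit $\Omega$ of $f$, let $X_\Omega$ be the image of $t^{-1}(\Omega)$ in $X$. By (\ref{E:glue}) these sets form a partition of $X$. Call $\Omega$ {\bf regular} if it is disjoint from $D$, and {\bf free} if it is regular and contains no periodic point. No iterate of $f$ is the identity, so the grand orbits which are not free lie in a countable union of proper subvarieties of $B$. The union $X_0$ of the corresponding sets $X_\Omega$ has measure zero in $X$.

\begin{prop}\label{P:leaves}
If $\Omega$ is regular then $X_\Omega$ is disjoint from $\sing\F$ and is a leaf of $\F$. If $\Omega$ is free, this leaf is biholomorphic to $\C^k-K$ for a closed totally disconnected set $K$.
\end{prop}
\begin{proof}
Let $\Omega$ be regular and $b\in\Omega$. Then $b\notin f(D)$, so $\pi$ is an isomorphism near $E_b$ and $t$ is a submersion along
\[
P_b=t^{-1}(b)=\overline U_b-\bigcup_{c\in f^{-1}(b)}\Phi(U_c)\,.
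\]
Each of the $d$ maps $\Phi:E_c\to E_b$ is an affine similarity of ratio at most $1/4$. By (\ref{E:small}) the closed balls $\Phi(\overline U_c)$ are pairwise disjoint and lie in the ball of radius $1/2$. Thus $P_b$ is a closed ball with $d$ round holes, and is connected. In $X$, its outer sphere is glued to one of the inner spheres of $P_{f(b)}$, and its inner spheres are glued to the outer spheres of the $P_c$, $c\in f^{-1}(b)$. This proves the first assertion.

Suppose that $\Omega$ is free. The graph with vertex set $\Omega$ and edges $b\to f(b)$ is then a tree. Consequently the affine isomorphisms $\Phi:E_b\to E_{f(b)}$ identify all the spaces $E_b$, $b\in\Omega$, with a single copy of $\C^k$. In this space $U_c\subset U_b$ when $b$ is a forward iterate of $c$. When neither of $b,c$ is an iterate of the other, $\overline U_b$ and $\overline U_c$ are disjoint, since they lie in the closures of different holes of $P_{b'}$, where $b'$ is their first common iterate. The pieces $P_b$ therefore fit together in $\C^k$ exactly as they do in $X$, and the leaf is biholomorphic to their union.

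Fix $b\in\Omega$ and use the metric of $E_b$. For $j\ge1$ the ball $U_{f^j(b)}$ has radius at least $4^j$, and $U_b$ lies in the concentric ball of half that radius. So these balls exhaust $\C^k$. The complement $K$ of the leaf satisfies
\[
K\cap U_b=\bigcap_{j\ge1}\ \bigcup_{c\in f^{-j}(b)}\overline U_c\,,
\]
where the $j$-th union consists of $d^j$ disjoint closed balls of radius at most $4^{-j}$. Thus $K\cap U_b$ is a Cantor set for every $b\in\Omega$, and $K$ is closed and totally disconnected.
\end{proof}

The description of $P_b$ above is valid for every $b\notin f(D)$. In particular the general fiber of $t$ is connected, and by (\ref{E:glue}) the pair $(X,\F)$ is a suspension of $f$. Theorem \ref{THM:D} follows. \qed

\subsection{Compact subvarieties tangent to the foliation}

\begin{prop}\label{P:subvarieties}
Every irreducible compact subvariety $Z\subset X$ of positive dimension which is tangent to $\F$ is contained in $X_0$.
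\end{prop}
\begin{proof}
The differentials of $t$ on $Z\cap P^\circ$ and of $\tau$ on $Z\cap\Sigma$ vanish on a dense open set of smooth points. So these maps are locally constant on $Z$. As $Z$ is connected, it lies in a single set $X_\Omega$. Suppose that $\Omega$ is free. Locally $Z$ lies in one plaque, so its inclusion in the leaf $X_\Omega$ is holomorphic. By Proposition \ref{P:leaves} we obtain an injective holomorphic map $Z\to\C^k$, which contradicts the maximum principle.
\end{proof}

\section{Proof of Theorem \ref{THM:B}}

We apply the construction of Section \ref{S:suspension} with $B=\Pu$, $k=n-1$ and $D=R$. The first assertion is Proposition \ref{P:leaves}.

\subsection{Transverse projective structures}
Suppose that $\F$ has a transverse projective structure on $X-A$, where $A$ is a proper closed analytic subset.

Only finitely many fibers of $\tau:\Sigma\to\Pu$ are contained in $A$. Indeed, each such fiber is an irreducible component of $A\cap\Sigma$, these components form a locally finite family, and each of these fibers meets the compact set $\partial U$. Let $\Delta\subset\Pu$ be the finite set formed by the corresponding values of $\tau$ and by the critical values of $f$. For $b\notin\Delta$, both $\tau^{-1}(b)\cap\Sigma$ and $P_b\cap P^\circ$ are connected manifolds not contained in $A$. They remain connected after $A$ is removed.

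Let $z$ be a local coordinate on $\Pu-\Delta$. On $P^\circ-A$, the Schwarzian derivative of the distinguished first integrals with respect to $z\circ t$ is a single-valued holomorphic function wherever $z\circ t$ is defined. It is locally constant on the fibers of $t$, hence constant on them. These functions define a projective structure $\mathcal S$ on $\Pu-\Delta$ which induces the given transverse structure on $P^\circ$. In the same way, the transverse structure on $\Sigma$ is induced through $\tau$ by a projective structure $\mathcal S'$ on $\Pu-\Delta$.

We compare them using (\ref{E:glue}). On $\Sigma_-$ we get $\mathcal S'=\mathcal S$. On $\Sigma_+$ we get $\mathcal S'=f^*\mathcal S$ outside a finite set. Hence $f$ preserves $\mathcal S$, and $f$ is integrable by Proposition \ref{P:integrable}.

Conversely, let $f$ be integrable, and let $q$ be a meromorphic $r$-differential with $f^*q=\lambda q$. Let $\omega$ be a local generator of the conormal bundle of $\F$. Write $t^*q$ (on $P^\circ$) or $\tau^*q$ (on $\Sigma$) as $u\,\omega^{\otimes r}$ with $u$ meromorphic. The multivalued form $u^{1/r}\omega$ is closed, so $\eta=\frac1r\,\frac{du}{u}$ satisfies
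\[
d\omega=\omega\wedge\eta\qquad\text{and}\qquad d\eta=0\,.
\]
By (\ref{E:glue}) the two definitions of $u$ differ by a locally constant factor, and give the same $\eta$. These forms define a flat meromorphic connection on the normal bundle of $\F$, which is a singular transverse affine structure in the sense of \cite{CP}.

\subsection{Fundamental group}
The tube $\overline U$ retracts onto $\Pu$, and a proper modification between manifolds does not change the fundamental group. So $\pi^{-1}(\overline U)$ is simply connected. It remains so after we remove the image under $\sigma$ of the zero section, which has real codimension at least four. The resulting space deformation retracts onto $P$. Since $X$ is obtained by identifying two connected boundary components of the simply connected manifold $P$, van Kampen's theorem gives $\pi_1(X)=\Z$.

\subsection{Meromorphic functions}
Let $n=3$ and let $\varphi$ be a meromorphic function on $X$. The fibers of $\Sigma$ are spherical shells in $\C^2$. By Levi's extension theorem, $\varphi_{|\Sigma}$ extends to a meromorphic function $\psi$ on $U(5/4)$. As $P^\circ$ is connected, $\varphi=\psi\circ\pi$ on $P^\circ$. Comparing the two expressions on $\Sigma_+$ and using the identity principle, we obtain
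\[
\psi\circ\Phi=\psi\qquad\text{on } U(5/4)\,.
\]
Let $I$ be the indeterminacy set of $\psi$; it has dimension at most one. Let $C\subset\Pu$ be the set of points $b$ such that $\psi:U_b-I\to\Pu$ is constant.

We claim that $C$ is infinite. Otherwise there is a disc $V$ which meets the Julia set and satisfies $\overline V\cap C=\emptyset$. Choose $b_0$ in a free grand orbit such that $I\cap\overline U_{b_0}$ is finite; only countably many points are excluded. Every point of this orbit has $d\ge2$ distinct preimages, and has an iterated preimage in $V$. Hence there are uncountably many sequences $(b_j)_{j\ge0}$, starting at $b_0$, which satisfy $f(b_{j+1})=b_j$ and visit $V$ infinitely often.

For each of these sequences the nested balls $\Phi^j(\overline U_{b_j})$ shrink to a point $x\in U_{b_0}$, and different sequences give different points. Choose a sequence for which $x\notin I$. Then $\psi$ is continuous at $x$, as a map to $\Pu$. Since $\psi=\psi\circ\Phi^j$, the restrictions of $\psi$ to $U_{b_j}$ converge uniformly to the constant $\psi(x)$. If $b\in\overline V$ is a limit point of $(b_j)$, it follows that $\psi=\psi(x)$ on $U_b-I$. So $b\in C$, a contradiction.

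Since $C$ is infinite, the derivatives of $\psi$ along the fibers of $\tau$ vanish on infinitely many fibers, hence identically. Thus $\psi=\psi_0\circ\tau$ for a rational function $\psi_0$ with $\psi_0\circ f=\psi_0$. Comparing degrees, we see that $\psi_0$ is constant. \qed

\section{Proof of Theorem \ref{THM:A}}

Let $f(z)=z^2+1$. The forward orbit $0,1,2,5,\dots$ of the critical point $0$ is infinite, so $f$ is not integrable. Let $(X,\F)$ be the suspension of dimension $n$ constructed above. By Theorem \ref{THM:B} the foliation $\F$ is not transversely projective. By Proposition \ref{P:subvarieties} the compact subvarieties of positive dimension tangent to it lie in the null set $X_0$.

Let $p:Y\to X$ be a generically finite covering, possibly the identity. Lemma \ref{L:descent} shows that $p^*\F$ is not transversely projective. Let $Y_0$ be the union of the critical set of $p$ with $p^{-1}(X_0)$; it has measure zero. Note that $\sing\F\subset X_0$ by Proposition \ref{P:leaves}. Suppose that an irreducible compact subvariety $Z$ of positive dimension is tangent to $p^*\F$ and is not contained in $Y_0$. Then $p(Z)$ has positive dimension, is tangent to $\F$, and is not contained in $X_0$. This contradicts Proposition \ref{P:subvarieties}.

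Finally, suppose that $p^*\F$ is the pull-back of a foliation under a meromorphic map to a manifold of dimension less than $n$. The closures of the general fibers of this map are compact subvarieties of positive dimension tangent to $p^*\F$, and they cover a dense open subset of $Y$. We have just seen that this is impossible. \qed

\section{Proof of Corollary \ref{COR:C}}

Let $X_J$ be the image of $t^{-1}(J)$ in $X$. It is compact. The set $J$ is completely invariant and contains no critical point, so it is a union of regular grand orbits. By Proposition \ref{P:leaves}, $X_J$ is a union of leaves and does not meet $\sing\F$. Near each of its points it is the preimage of $J$ under one of the submersions $t$ and $\tau$, which gives the local product structure. Every grand orbit contained in $J$ is dense in $J$. Hence every leaf contained in $X_J$ is dense in $X_J$.

For the last assertion take the Blaschke product
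\[
f(z)=z\,\frac{2z-1}{2-z}\,.
\]
The unit disc and its exterior are the basins of the attracting fixed points $0$ and $\infty$, so $J$ is the unit circle. The critical points $2\pm\sqrt3$ do not lie on it. Therefore $X_J$ is a smooth compact real analytic hypersurface invariant by $\F$, and in particular it is Levi-flat. The critical point $2-\sqrt3$ is mapped into the punctured disc $0<|z|<1/2$. This punctured disc is mapped into itself and $|f(z)|<|z|$ there, so the orbit of $2-\sqrt3$ is infinite. Thus $f$ is not integrable, and $\F$ is not transversely projective. \qed

\end{document}
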